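\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{op}{Open Problem}
\newcommand{\mm}{\mathfrak m}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\AAA}{\mathcal A}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathbb B}

\begin{document}

\title{On the quasiconformal rigidity of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasiconformal mapping, FQC mapping, quasisymmetric embedding, finite representability, invariant mean, snowflake.}

\begin{abstract}
Let $E$ and $E'$ be real Banach spaces, and suppose that some domain in $E$ is mapped quasiconformally onto a domain in $E'$. We prove a dichotomy. Either each of the two spaces $X=E,E'$ embeds uniformly into the unit ball of a space finitely representable in $\ell_2(X)$, or $E$ and $E'$ have the same finite-dimensional subspaces up to a constant depending only on the dilatation. We also prove that a quasisymmetric embedding of $E$ into $E'$ can always be replaced by a snowflake embedding into an ultrapower of $\ell_p(E')$. It follows that a separable Banach space embeds quasisymmetrically into Hilbert space if and only if it embeds linearly into $L_0$, and that every other separable Banach lattice of finite cotype has its local structure determined by its quasiconformal structure.
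\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

V\"ais\"al\"a's theory of freely quasiconformal (FQC) mappings \cite{Vai1,Vai2} concerns homeomorphisms between domains in two Banach spaces $E$ and $E'$. Many Euclidean theorems survive in this setting. One example is the subinvariance of uniform domains, proved by Huang, Vuorinen and Wang \cite{HVW}. Such theorems hold for arbitrary $E$ and $E'$, and they leave aside a more basic matter: for which pairs of spaces does a quasiconformal mapping exist at all?

In finite dimensions a quasiconformal mapping has an invertible derivative almost everywhere. Hence $E$ and $E'$ are isomorphic, with a constant controlled by the dilatation. For bilipschitz and uniform homeomorphisms there is an infinite-dimensional substitute, due to Ribe \cite{Ri}: the two spaces have the same local structure. A conclusion of this kind is the natural one, since even bilipschitz equivalent separable spaces need not be isomorphic \cite{OAI,Ta}. The proofs of Ribe's theorem rest on a two-sided linear bound for distances at small or at large scales. A quasisymmetric mapping need not satisfy such a bound at any scale.

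V\"ais\"al\"a asked whether all separable infinite-dimensional Banach spaces are quasisymmetrically equivalent \cite[8.3.1]{Vai2}. Naor \cite{Na} showed that they are not, by means of the metric cotype of Mendel and Naor \cite{MN}. Write $q_E$ for the infimum of the cotypes of $E$.

\begin{Thm}[\cite{Na}]\label{ThmA}
If $E'$ has nontrivial type and $E$ embeds quasisymmetrically into $E'$, then $q_E\le q_{E'}$.
\end{Thm}

This theorem controls one numerical invariant, and it does not distinguish any two spaces of cotype $2$. The questions that remain may be put as follows.

\begin{op}\label{op1}
For which Banach spaces does quasiconformal equivalence preserve the local structure?
\end{op}

\begin{op}\label{op2}
Which Banach spaces embed quasisymmetrically into Hilbert space?
\end{op}

We show that rigidity in the sense of Open Problem \ref{op1} can fail in only one situation, and we solve Open Problem \ref{op2}. The situation is described by the next definition; the remaining terminology is explained in Section \ref{sec-2}.

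\begin{defin}\label{def1}
A Banach space $E$ is \emph{compressible} if the whole space $E$ embeds uniformly into the unit ball of some Banach space that is finitely representable in $\ell_2(E)$. Otherwise $E$ is \emph{incompressible}.
\end{defin}

This is a local variant of the property in Problem (1) of Lindenstrauss's survey \cite{Li}. Our main result is a quasiconformal form of Ribe's theorem. It requires only that the metric dilatation $H_f$ be bounded on a set of second category, so it applies to every FQC mapping.

\begin{thm}\label{thm1}
Suppose that $f:D\to D'$ is a homeomorphism between domains $D\subset E$ and $D'\subset E'$, and that $H_f(x)<H$ on a set of second category. Then at least one of the following holds.
\begin{enumerate}
\item Both $E$ and $E'$ are compressible.
\item There are Banach spaces $F\supset E$ and $F'\supset E'$, finitely representable in $E$ and in $E'$ respectively, and an $L$-bilipschitz homeomorphism of $F$ onto $F'$, where $L=L(H)$. In particular, $E$ and $E'$ have the same local structure, with a constant depending only on $H$.
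\end{enumerate}
\end{thm}

Embeddings behave differently. For example, $L_1$ embeds quasisymmetrically into $L_2$ by a snowflake embedding, although it is not crudely finitely representable there. Our second result shows that, up to $\ell_p$-sums and ultrapowers, snowflaking accounts for all quasisymmetric embeddability.

\begin{thm}\label{thm2}
Suppose that some ball in $E$ has an $\eta$-quasisymmetric embedding into $E'$, and let $1\le p<\infty$. Then there are $\alpha\in(0,1]$ and a mapping $b$ of $E$ into an ultrapower of $\ell_p(E')$ such that
\[
\eta(1)^{-1}|x-y|^\alpha\le |b(x)-b(y)|\le\eta(1)|x-y|^\alpha
\]
for all $x,y\in E$. Moreover, $t^\alpha\le\eta(t)$ for all $t>0$.
\end{thm}

The following is the answer to Open Problem \ref{op2}.

\begin{cor}\label{cor1}
For a separable Banach space $E$, the following are equivalent.
\begin{enumerate}
\item Some ball in $E$ embeds quasisymmetrically into a Hilbert space.
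\item $E$ embeds quasisymmetrically into a Hilbert space.
\item For some $\alpha\in(0,1]$, the space $(E,|x-y|^\alpha)$ has a bilipschitz embedding into a Hilbert space.
\item $E$ is linearly isomorphic to a subspace of $L_0$.
\end{enumerate}
\end{cor}

Call $E$ \emph{quasiconformally rigid} if conclusion (2) of Theorem \ref{thm1} holds for every $E'$ and every $f$ as in that theorem. For a large class of spaces compressibility can be identified exactly, and the two theorems combine as follows.

\begin{cor}\label{cor2}
Suppose that $E$ is separable and that its unit sphere embeds uniformly into a Hilbert space. Then $E$ embeds quasisymmetrically into a Hilbert space, or $E$ is quasiconformally rigid.
\end{cor}

The hypothesis on the sphere is satisfied by all separable Banach lattices of finite cotype \cite{OS,Ch}, by noncommutative $L_p$-spaces with $1\le p<\infty$ \cite{Ra2}, and by their subspaces. A second source of rigid spaces needs no such hypothesis.

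\begin{cor}\label{cor3}
Suppose that $E$ is superreflexive and has an infinite-dimensional closed subspace containing no $\ell_p$, $1\le p<\infty$. Then $E$ is quasiconformally rigid.
\end{cor}

Thus the following spaces are quasiconformally rigid.
\begin{itemize}
\item Every separable Banach lattice that has finite cotype but not cotype $2$. This includes $\ell_p$ and $L_p$ for $2<p<\infty$, and also the $2$-convexified Tsirelson space, for which $q_E=2$.
\item The Schatten classes $S_p$ with $1<p<\infty$, $p\ne2$, and the spaces $\ell_p(\ell_q)$ with $1<q<p\le2$. These have nontrivial type and do not embed linearly into $L_1$ \cite{Pi,KS}, so Theorem \ref{ThmC} below excludes them from $L_0$.
\item Ferenczi's uniformly convex hereditarily indecomposable space \cite{Fe}.
\end{itemize}
The spaces $S_p$, $1<p<2$, and the spaces $\ell_p(\ell_q)$ above have cotype $2$. By Corollary \ref{cor1}, no ball in them embeds quasisymmetrically into Hilbert space. Theorem \ref{ThmA} does not detect this.

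We remark that Theorem \ref{thm1} says nothing about a pair of compressible spaces. In particular, we do not determine here which subspaces of $L_0$ are quasisymmetrically homeomorphic to Hilbert space.

The idea behind Theorem \ref{thm1} is this. Displace the points of $E$ by a bounded uniformly continuous field. If this changes the local stretching of a quasisymmetric mapping by a large factor on a substantial set, then certain bounded mappings built from the field must oscillate in \emph{every} direction. Averaging these mappings compresses $E$. In an incompressible space, therefore, the stretching at almost every point agrees with the stretching along both the straight segments of $E$ and the preimages of the straight segments of $E'$. The first comparison bounds it from below, and the second bounds it from above.

Averaging by an invariant mean on a Banach space is a method taken from Aharoni, Maurey and Mityagin \cite{AMM}. Passing to ultrapowers in order to obtain bilipschitz mappings is taken from Heinrich and Mankiewicz \cite{HM}.

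Section \ref{sec-2} contains the preliminaries. Theorem \ref{thm1} is proved in Section \ref{sec-3}, and Theorem \ref{thm2} and the corollaries in Section \ref{sec-4}.

\section{Preliminaries}\label{sec-2}

\subsection{Notation}
All Banach spaces are real, and $E$, $E'$ have dimension at least $2$. Norms are written $|\cdot|$, and $\BB(x,r)$ is the open ball with center $x$ and radius $r$. For a domain $D$, we write $d_D(x)$ for the distance from $x$ to the complement of $D$; it is infinite if $D$ is the whole space. We fix a unit vector $e\in E$.

A \emph{uniform embedding} is an injective mapping that is uniformly continuous and has a uniformly continuous inverse on its image. By $L_0$ we mean the space of measurable functions on a probability space, with the topology of convergence in measure.

\subsection{Local structure}
A space $X$ is \emph{finitely representable} in $Y$ if, for every $\varepsilon>0$, each finite-dimensional subspace of $X$ is $(1+\varepsilon)$-isomorphic to a subspace of $Y$. Equivalently, $X$ is isometric to a subspace of an ultrapower $Y_\UU$. If a fixed constant takes the place of $1+\varepsilon$, then $X$ is \emph{crudely} finitely representable in $Y$. Two spaces have \emph{the same local structure} if each is crudely finitely representable in the other. We regard $Y$ as the subspace of constant families in $Y_\UU$.

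We shall use three known results.

\begin{Thm}[\cite{Ri,HM}]\label{ThmB}
If there is an $L$-bilipschitz homeomorphism between two Banach spaces, then they have the same local structure, with a constant depending only on $L$.
\end{Thm}

\begin{Thm}[{\cite{AMM}; see also \cite[Chapter 8]{BL}}]\label{ThmC}
A separable Banach space embeds uniformly into a Hilbert space if and only if it is linearly isomorphic to a subspace of $L_0$. Such a space has cotype $2$. By Nikishin's theorem it embeds linearly into $L_r$ for every $0<r<1$, and into $L_1$ if it has nontrivial type.
\end{Thm}

\begin{Thm}[\cite{Ro}, building on \cite{Ra1}]\label{ThmD}
If an infinite-dimensional Banach space embeds uniformly into the unit ball of a superreflexive space, then it contains an isomorphic copy of $\ell_p$ for some $1\le p<\infty$.
\end{Thm}

We also need two classical facts of Schoenberg \cite[Chapter 8]{BL}. For $0<r\le2$, the space $L_r$ with the metric $\|x-y\|_r^{r/2}$ embeds isometrically into a Hilbert space. Every Hilbert space embeds uniformly into the unit sphere of a Hilbert space.

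\subsection{Quasisymmetric mappings}
Let $\eta:[0,\infty)\to[0,\infty)$ be a homeomorphism with $\eta(1)\ge1$. An embedding $g$ is \emph{$\eta$-quasisymmetric}, or $\eta$-QS, if
\[
|g(y)-g(x)|\le\eta\Big(\frac{|y-x|}{|z-x|}\Big)|g(z)-g(x)|
\]
whenever $z\ne x$. Its inverse is then $\eta'$-QS, where $\eta'(t)=1/\eta^{-1}(1/t)$.

We call $g$ \emph{normalized} if it is defined at $0$ and $e$, with $g(0)=0$ and $|g(e)|=1$. In that case
\begin{equation}\label{eq-equi}
|g(x)|\le\eta(|x|),\qquad |g(y)-g(x)|\le\eta(2|y-x|)\big(1+\eta(|x|)\big).
\end{equation}
For the second inequality, choose $z\in\{0,e\}$ with $|z-x|\ge1/2$. The inverse mapping satisfies \eqref{eq-equi} with $\eta'$ in place of $\eta$. Thus normalized $\eta$-QS mappings and their inverses are uniformly bounded and uniformly equicontinuous on bounded sets.

\begin{lem}\label{lem1}
Let $g_i:U_i\to E'$, $i\in I$, be normalized $\eta$-QS embeddings of sets $U_i\subset E$, and let $\UU$ be an ultrafilter on $I$. Suppose that each bounded subset of $E$ lies in $U_i$ for $\UU$-almost all $i$. Then
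\[
G\big((u_i)_\UU\big)=\big(g_i(u_i)\big)_\UU
\]
defines an $\eta$-QS embedding $G:E_\UU\to E'_\UU$. If each bounded subset of $E'$ lies in $g_i(U_i)$ for $\UU$-almost all $i$, then $G$ is onto.
\end{lem}

\begin{proof}
By \eqref{eq-equi}, the mapping $G$ is well defined and continuous. By the same bounds for the inverses, it is injective with continuous inverse, and under the last hypothesis $(g_i^{-1}(v_i))_\UU$ is a preimage of $(v_i)_\UU$. The QS inequality passes to the limit because $\eta$ is continuous.
\end{proof}

\begin{lem}\label{lem2}
If $f:\BB(x_0,r)\to E'$ is an $\eta$-QS embedding, then there is an $\eta$-QS embedding $E_\UU\to E'_\UU$, where $\UU$ is a free ultrafilter on $\mathbb N$. If the image of $f$ is open, this embedding can be chosen onto.
\end{lem}

\begin{proof}
For $n>1/r$ put $\lambda_n=|f(x_0+e/n)-f(x_0)|$, and apply Lemma \ref{lem1} to
\[
g_n(u)=\lambda_n^{-1}\big(f(x_0+u/n)-f(x_0)\big),\qquad |u|<nr.
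\]
Since $\lambda_n\to0$, the images of the $g_n$ contain arbitrarily large balls about $0$ when the image of $f$ is open.
\end{proof}

\subsection{Metric dilatation}
For a homeomorphism $f:D\to D'$ and $x\in D$, set
\[
H_f(x)=\limsup_{r\to0}\frac{\sup_{|u|=r}|f(x+u)-f(x)|}{\inf_{|u|=r}|f(x+u)-f(x)|}.
\]
A $\psi$-FQC mapping is locally $\eta$-QS with $\eta=\eta(\psi)$ \cite[Theorem 5.10]{Vai1}, so it satisfies $H_f\le\eta(1)$ everywhere.

The next lemma combines Baire's theorem with V\"ais\"al\"a's passage from weak quasisymmetry to quasisymmetry \cite[Section 6]{Vai2}. We include the proof.

\begin{lem}\label{lem3}
If $H_f(x)<H$ on a set of second category, then $f$ is $\eta$-QS on some ball in $D$, with $\eta$ depending only on $H$.
\end{lem}

\begin{proof}
Let $P_n$ be the set of all $x\in D$ such that $d_D(x)\ge2/n$ and
\[
|f(x+u)-f(x)|\le H|f(x+v)-f(x)|\quad\text{whenever } |u|=|v|\le1/n.
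\]
These sets are closed, and their union is of second category. So some $P_n$ contains a ball $\BB(x_0,3r)$ with $2r\le1/n$. Put $B_1=\BB(x_0,r)$.

Let $x,y,z\in B_1$ with $|y-x|\le|z-x|=s$. Spheres in $E$ are connected, so there is a point $w$ with $|w-x|=|w-y|=s$. Both $x$ and $w$ belong to $P_n$. Hence
\begin{equation}\label{eq-weak}
|f(y)-f(x)|\le(H+1)|f(w)-f(x)|\le H_1|f(z)-f(x)|,
\end{equation}
where $H_1=H(H+1)$.

Choose a ball $B'\subset f(B_1)$ about $f(x_0)$, and then a ball $B_2\subset B_1$ about $x_0$ with $f(B_2)\subset B'$. Let $x,y,z\in B_2$ with $z\ne x$, and put $t=|y-x|/|z-x|$.

If $t\le m$ for a positive integer $m$, divide $[x,y]$ into $m$ equal parts. Applying \eqref{eq-weak} to consecutive parts gives
\[
|f(y)-f(x)|\le mH_1^m|f(z)-f(x)|.
\]

If $t\le3^{-k}$ for a positive integer $k$, consider the arc $f^{-1}([f(x),f(z)])\subset B_1$. It contains points $z_0,\dots,z_k$ with $|z_j-x|=3^{-j}|z-x|$. For $i<j$ we have $|y-x|\le|z_j-x|\le|z_j-z_i|$, so \eqref{eq-weak} gives
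\[
|f(y)-f(x)|\le H_1^2|f(z_j)-f(z_i)|.
\]
The $k+1$ points $f(z_j)$ lie on a segment of length $|f(z)-f(x)|$. Therefore
\[
|f(y)-f(x)|\le k^{-1}H_1^2|f(z)-f(x)|.
\]
The two estimates show that $f$ is $\eta$-QS on $B_2$ with $\eta=\eta(H)$.
\end{proof}

\subsection{Invariant means}
The additive group of $E$ is abelian, so there is a translation invariant mean $\mm$ on the space of all bounded real functions on $E$. We write $\mm_x\,\phi(x)$ for the mean of $\phi$.

A set is \emph{null} if its indicator function has mean zero. A statement holds \emph{almost everywhere} if it holds outside a null set. Finite unions of null sets are null, and $E$ is not null. We shall not take countable unions of null sets.

\section{The proof of Theorem \ref{thm1}}\label{sec-3}

The main part of the proof is the following global statement.

\begin{prop}\label{prop1}
Suppose that $E$ is incompressible and that $g:E\to E'$ is an $\eta$-QS homeomorphism. Then there are an ultrafilter $\VV$ and closed subspaces
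\[
E\subset F\subset E_\VV,\qquad E'\subset F'\subset E'_\VV
\]
such that $F$ and $F'$ are $L$-bilipschitz homeomorphic, with $L=16\,\eta(2)^8$.
\end{prop}

\noindent{\bf Basic assumption.}\quad
In Subsections \ref{ss1}--\ref{ss4}, the space $E$ and the mapping $g$ are as in Proposition \ref{prop1}, and $\mm$ is a fixed invariant mean on $E$. We put
\[
C=2\eta(2)^2,\qquad \sigma(x)=|g(x+e)-g(x)|,\qquad \rho_n(x)=n\,|g(x+e/n)-g(x)|
\]
for $x\in E$ and $n\in\mathbb N$. We also put
\[
g_x(u)=\frac{g(x+u)-g(x)}{\sigma(x)}.
\]
Each $g_x$ is a normalized $\eta$-QS homeomorphism of $E$ onto $E'$. Finally, $\AAA$ and $\AAA'$ denote the vector spaces of bounded uniformly continuous mappings $E\to E$ and $E\to E'$, respectively.

\medskip

We shall prove that, for each $a\in\AAA$ and each $n\in\mathbb N$,
\begin{equation}\label{eq-main1}
C^{-1}\rho_n(x)\le\rho_n(x+a(x))\le C\rho_n(x)\quad\text{almost everywhere},
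\end{equation}
and
\begin{equation}\label{eq-main2}
C^{-1}\sigma(x)\le\rho_n(x)\le C^2\sigma(x)\quad\text{almost everywhere}.
\end{equation}
The essential point is that $C$ depends neither on $a$ nor on $n$.

\subsection{Two lemmas}\label{ss1}

Incompressibility enters only through the first lemma. We give $E^k$ the norm of $\ell_2^k(E)$.

\begin{lem}\label{lem4}
Let $A:E\to E^k$ be bounded and uniformly continuous, and let $\delta>0$. Then
\[
\inf_{|w|=\delta}\ \mm_x\,|A(x+w)-A(x)|^2=0.
\]
\end{lem}

\begin{proof}
Put $\varrho(w)=(\mm_x|A(x+w)-A(x)|^2)^{1/2}$. By Minkowski's inequality and the invariance of $\mm$, the function $\varrho$ is even and subadditive. It is also bounded and tends to $0$ as $w\to0$, so it is continuous.

Suppose on the contrary that $\varrho(w)\ge c>0$ whenever $|w|=\delta$. Define
\[
\varrho_*(w)=\Big(\int_0^1\varrho(tw)^2\,dt\Big)^{1/2}.
\]
This function is again subadditive and tends to $0$ as $w\to0$. If $|u|=1$, then $\varrho(tu)+\varrho((t+\delta)u)\ge c$ for all $t$. Hence for $s\ge2\delta$,
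\[
s\,\varrho_*(su)^2=\int_0^s\varrho(tu)^2\,dt
\ge\frac12\int_0^{s-\delta}\big(\varrho(tu)^2+\varrho((t+\delta)u)^2\big)\,dt
\ge\frac{c^2s}{8}.
\]
By subadditivity it follows that, for every $n\in\mathbb N$,
\begin{equation}\label{eq-sep}
\varrho_*(w)\ge\frac{c}{3n}\quad\text{whenever } |w|\ge\frac{2\delta}{n}.
\end{equation}

We now realize $\varrho_*$ in a Banach space. Fix a free ultrafilter $\UU$ on $\mathbb N$, and define a mean on the bounded functions on $E\times[0,1]$ by
\[
\mathfrak n(\phi)=\lim_{N\to\UU}\frac1N\sum_{j=1}^N\mm_x\,\phi(x,j/N).
\]
Give the space of bounded mappings $\xi:E\times[0,1]\to E^k$ the seminorm $\mathfrak n(|\xi|^2)^{1/2}$. Let $Z$ be the completion of its quotient by the kernel of this seminorm.

Every mean is a weak$^*$ limit of finitely supported probability measures. For such a measure, the corresponding seminorm is induced by a linear mapping into $\ell_2(E)$. These seminorms are all bounded by the supremum norm, so their convergence is uniform on the unit sphere of each finite-dimensional subspace. Therefore $Z$ is finitely representable in $\ell_2(E)$.

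Define $\Phi:E\to Z$ by $\Phi(w)(x,t)=A(x+tw)$. Then $\Phi$ is bounded. The invariance of $\mm$ and the continuity of $\varrho$ give
\[
|\Phi(w)-\Phi(w')|=\varrho_*(w-w').
\]
By \eqref{eq-sep}, a multiple of $\Phi$ is a uniform embedding of $E$ into the unit ball of $Z$. Thus $E$ is compressible, which is a contradiction.
\end{proof}

\begin{lem}\label{lem5}
For all $x,y\in E$,
\begin{equation}\label{eq-sigma}
|\log\sigma(y)-\log\sigma(x)|\le\log\big(1+2\eta(|y-x|)\big).
\end{equation}
Moreover, the formula $a'(x)=g_x(a(x))$ defines a bijection $a\mapsto a'$ of $\AAA$ onto $\AAA'$.
\end{lem}

\begin{proof}
Quasisymmetry, with centers $x$ and $x+e$, gives
\[
|\sigma(y)-\sigma(x)|\le|g(y)-g(x)|+|g(y+e)-g(x+e)|\le2\eta(|y-x|)\sigma(x).
\]
By symmetry in $x$ and $y$ this implies \eqref{eq-sigma}.

Next, we have
\[
g_{x+w}(u)=\frac{\sigma(x)}{\sigma(x+w)}\big(g_x(u+w)-g_x(w)\big).
\]
By \eqref{eq-equi} and \eqref{eq-sigma}, the mapping $(x,u)\mapsto g_x(u)$ is bounded and uniformly continuous on $E\times\BB(0,R)$ for every $R$. If $u=g_x^{-1}(v)$, then
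\[
g_x^{-1}(v)-g_y^{-1}(v)=g_y^{-1}(g_y(u))-g_y^{-1}(g_x(u)).
\]
So the bounds \eqref{eq-equi} for the inverses show that $(x,v)\mapsto g_x^{-1}(v)$ has the same property. The second assertion follows.
\end{proof}

\subsection{The proof of \eqref{eq-main1}}\label{ss2}

Fix $a\in\AAA$ and $n\in\mathbb N$. Put $\delta=1/n$ and $\tau(x)=x+a(x)$. By the definition of $a'$,
\begin{equation}\label{eq-tau}
g(\tau(x))=g(x)+\sigma(x)a'(x).
\end{equation}

Let $\theta(x)=\log\sigma(x)/\log(1+2\eta(1))$. By \eqref{eq-sigma}, the function $\theta$ is uniformly continuous, and $|\theta(y)-\theta(x)|\le1$ whenever $|y-x|\le1$. Define $A:E\to E^4$ by
\[
A(x)=\big(a(x),\ g^{-1}(a'(x)),\ (\cos\theta(x))\,e,\ (\sin\theta(x))\,e\big).
\]
Both $g$ and $g^{-1}$ are bounded and uniformly continuous on bounded sets. Hence $A$ is bounded and uniformly continuous.

Suppose that $|y-x|=\delta$ and that $|A(y)-A(x)|$ is small. The first component of $A$ shows that $a(y)-a(x)$ is small. The second shows that $a'(y)-a'(x)$ is small. Since $|\theta(y)-\theta(x)|\le1$, the last two show that $\sigma(y)/\sigma(x)$ is close to $1$. All of this is uniform in $x$ and $y$, and $a'$ is bounded. So there is $\varepsilon>0$ such that the conditions
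\begin{equation}\label{eq-close}
|y-x|=\delta,\qquad |A(y)-A(x)|<\varepsilon
\end{equation}
imply
\begin{equation}\label{eq-close2}
|a(y)-a(x)|\le\frac\delta2,\qquad
|\sigma(y)a'(y)-\sigma(x)a'(x)|\le\frac{\sigma(x)}{2\eta(n)}.
\end{equation}

Assume that \eqref{eq-close} holds. Quasisymmetry gives $\sigma(x)\le\eta(n)|g(y)-g(x)|$. Together with \eqref{eq-tau} and \eqref{eq-close2}, this yields
\begin{equation}\label{eq-ratio}
\frac12\le\frac{|\tau(y)-\tau(x)|}{\delta}\le2,\qquad
\frac12\le\frac{|g(\tau(y))-g(\tau(x))|}{|g(y)-g(x)|}\le2.
\end{equation}
For any two points $z,z'$ with $\delta/2\le|z'-z|\le2\delta$, quasisymmetry also gives
\[
\eta(2)^{-1}\delta\rho_n(z)\le|g(z')-g(z)|\le\eta(2)\,\delta\rho_n(z).
\]
We apply this to the pairs $(x,y)$ and $(\tau(x),\tau(y))$. By \eqref{eq-ratio}, we obtain
\begin{equation}\label{eq-good}
C^{-1}\rho_n(x)\le\rho_n(\tau(x))\le C\rho_n(x).
\end{equation}

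Let $N$ be the set of points $x$ at which \eqref{eq-good} fails. The point $y$ does not appear in \eqref{eq-good}. Hence for $x\in N$ we have $|A(x+w)-A(x)|\ge\varepsilon$ for \emph{every} $w$ with $|w|=\delta$. It follows that
\[
\varepsilon^2\,\mm(\mathbf 1_N)\le\inf_{|w|=\delta}\mm_x|A(x+w)-A(x)|^2.
\]
The right-hand side vanishes by Lemma \ref{lem4}. Thus $N$ is null, and \eqref{eq-main1} is proved.

\subsection{The proof of \eqref{eq-main2}}\label{ss3}

For the lower bound we follow the segment $[x,x+e]$. The triangle inequality and \eqref{eq-main1}, applied to the $n$ constant mappings $je/n$, give
\[
\sigma(x)\le\frac1n\sum_{j=0}^{n-1}\rho_n(x+je/n)\le C\rho_n(x)
\]
almost everywhere.

For the upper bound we follow the preimage of the segment $[g(x),g(x+e)]$. This is where the surjectivity of $g$ is essential. For $M\in\mathbb N$ and $0\le j\le M$, put
\[
a_j(x)=g_x^{-1}\Big(\frac jM\,g_x(e)\Big).
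\]
By Lemma \ref{lem5}, each $a_j$ belongs to $\AAA$. We have $a_0=0$, $a_M=e$, and
\begin{equation}\label{eq-seg}
|g(x+a_j(x))-g(x+a_i(x))|=\frac{|j-i|}{M}\,\sigma(x).
\end{equation}
The mappings $g_x^{-1}$ are uniformly equicontinuous on the closed unit ball. So we may fix $M$ such that $|a_{j+1}(x)-a_j(x)|\le1/n$ for all $j$ and all $x$. By \eqref{eq-main1}, almost every $x$ satisfies
\begin{equation}\label{eq-all}
\rho_n(x)\le C\rho_n(x+a_j(x))\quad\text{for all } 0\le j\le M.
\end{equation}

Fix such a point $x$, and write $z_j=x+a_j(x)$. Let $j_0=0$. Given $j_i$, let $j_{i+1}$ be the least index $j>j_i$ with $|z_j-z_{j_i}|\ge1/n$, as long as there is one. Suppose that this process ends with $j_m$. Then
\[
\frac1n\le|z_{j_{i+1}}-z_{j_i}|<\frac2n\quad(0\le i<m),\qquad |z_M-z_{j_m}|<\frac1n.
\]
Since $|z_M-z_0|=1$, we get $n<2m+1$, that is, $m\ge n/2$. By quasisymmetry and \eqref{eq-seg},
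\[
\frac1n\rho_n(z_{j_i})\le\eta(1)|g(z_{j_{i+1}})-g(z_{j_i})|=\eta(1)\frac{j_{i+1}-j_i}{M}\sigma(x).
\]
Summing over $0\le i<m$ and using \eqref{eq-all}, we find
\[
\frac{m}{nC}\,\rho_n(x)\le\eta(1)\sigma(x).
\]
Hence $\rho_n(x)\le2\eta(1)C\sigma(x)\le C^2\sigma(x)$. This completes the proof of \eqref{eq-main2}.

\subsection{The proof of Proposition \ref{prop1}}\label{ss4}

The complements of null sets form a filter on $E$. Let $\VV$ be an ultrafilter containing it. By Lemma \ref{lem1}, the family $(g_x)_{x\in E}$ induces an $\eta$-QS homeomorphism $G:E_\VV\to E'_\VV$. Put
\[
F_0=\{(a(x))_\VV:a\in\AAA\},\qquad F_0'=\{(a'(x))_\VV:a'\in\AAA'\}.
\]
These are linear subspaces containing $E$ and $E'$, respectively. Lemma \ref{lem5} shows that $G(F_0)=F_0'$.

For $a\in\AAA$ and $n\in\mathbb N$, we have
\[
n\,|g_x(a(x)+e/n)-g_x(a(x))|=\frac{\rho_n(x+a(x))}{\sigma(x)}.
\]
By \eqref{eq-main1} and \eqref{eq-main2}, this quantity lies in $[C^{-2},C^3]$ almost everywhere. Taking the limit along $\VV$ gives
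\begin{equation}\label{eq-G}
C^{-2}\le n\,|G(u+e/n)-G(u)|\le C^3\quad\text{for all } u\in F_0,\ n\in\mathbb N.
\end{equation}

Let $u,v\in F_0$ with $0<|u-v|\le1$, and choose $n$ with $1/(2n)\le|u-v|\le1/n$. By quasisymmetry and \eqref{eq-G},
\[
|G(v)-G(u)|\le\frac{\eta(1)C^3}{n}\le C^4|u-v|
\]
and
\[
|G(v)-G(u)|\ge\frac{1}{\eta(2)C^2n}\ge C^{-4}|u-v|.
\]
Thus the homeomorphism $G:F_0\to F_0'$ and its inverse are locally $C^4$-Lipschitz. Their domains are linear spaces, so both are $C^4$-Lipschitz globally. Consequently $G$ is a $C^4$-bilipschitz homeomorphism between the closures $F$ and $F'$ of $F_0$ and $F_0'$. Since $C^4=16\eta(2)^8$, the proposition follows.\qed

\subsection{The proof of Theorem \ref{thm1}}

By Lemma \ref{lem3}, the mapping $f$ is $\eta$-QS on a ball, with $\eta=\eta(H)$. The image of this ball is open. So Lemma \ref{lem2} provides an $\eta$-QS homeomorphism $g:E_\UU\to E'_\UU$.

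Suppose that (1) fails, and assume first that $E$ is incompressible. Then $E_\UU$ is incompressible too, because it contains $E$ and because $\ell_2(E_\UU)$ is finitely representable in $\ell_2(E)$. Apply Proposition \ref{prop1} to $g$. We obtain $L$-bilipschitz homeomorphic spaces $F\supset E$ and $F'\supset E'$ with $L=L(H)$. They are subspaces of iterated ultrapowers of $E$ and $E'$, so they are finitely representable in $E$ and $E'$, respectively.

If instead $E'$ is incompressible, the same argument applies to $g^{-1}$. In either case the last assertion of (2) follows from Theorem \ref{ThmB}.\qed

\section{The proofs of Theorem \ref{thm2} and the corollaries}\label{sec-4}

\subsection{The proof of Theorem \ref{thm2}}

The quasisymmetry condition is linear in the $p$-th powers of the image distances. We use this to look for a fixed ray in a cone of kernels.

Consider the functions $k:E\times E\to[0,\infty)$ that are pointwise limits of nets of functions of the form $|\phi(x)-\phi(y)|^p$, where $\phi:E\to\ell_p(E')$ is arbitrary. Let $\KK$ consist of those $k$ that also satisfy
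\begin{equation}\label{eq-cone}
k(x,y)\le\eta\Big(\frac{|y-x|}{|z-x|}\Big)^pk(x,z)\quad\text{whenever } z\ne x.
\end{equation}
Taking $\ell_p$-sums of mappings shows that $\KK$ is a convex cone. It is closed under pointwise convergence. It is invariant under the continuous linear operators induced by the substitutions $x\mapsto tx+v$, where $t>0$ and $v\in E$.

The cone $\KK$ is not $\{0\}$. Indeed, take the mappings $g_n$ from the proof of Lemma \ref{lem2} and extend them by zero to all of $E$. Then $\lim_\UU|g_n(x)-g_n(y)|^p$ belongs to $\KK$ and equals $1$ at $(0,e)$.

For each $k\in\KK$, the function $k^{1/p}$ is a pseudometric. By \eqref{eq-cone}, it vanishes identically if it vanishes at one pair of distinct points. If $k(0,e)=1$, then $k(0,x)\le\eta(|x|)^p$ for all $x$. Hence $\{k\in\KK:k(0,e)=1\}$ is a compact convex base of $\KK$.

We next recall a standard fixed-ray argument.

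\begin{lem}\label{lem6}
Let $\mathcal T$ be a commuting family of the above operators, and let $\KK_0\ne\{0\}$ be a closed convex subcone of $\KK$ invariant under $\mathcal T$. Then $\KK_0$ contains a nonzero common eigenvector of $\mathcal T$, with positive eigenvalues.
\end{lem}

\begin{proof}
By Zorn's lemma and the compactness of the base, $\KK_0$ contains a minimal nonzero closed convex invariant subcone $\KK_1$. Let $T\in\mathcal T$. The mapping $k\mapsto Tk/(Tk)(0,e)$ is a continuous self-mapping of the base of $\KK_1$. By the Schauder--Tychonoff theorem it has a fixed point. So for some $\lambda>0$ the subcone $\{k\in\KK_1:Tk=\lambda k\}$ is nonzero. It is closed and convex, and it is invariant because $\mathcal T$ is commutative. By minimality it equals $\KK_1$.
\end{proof}

Apply Lemma \ref{lem6} to the translations. We get a nonzero $k\in\KK$ and a homomorphism $\chi:E\to(0,\infty)$ with
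\[
k(x+v,y+v)=\chi(v)k(x,y).
\]
For $v\ne0$ and $n\in\mathbb N$, inequality \eqref{eq-cone} gives
\[
\chi(v)^nk(0,nv)=k(nv,2nv)\le\eta(1)^pk(nv,0).
\]
Thus $\chi(v)\le1$. The same holds for $-v$, so $\chi=1$.

The translation invariant elements of $\KK$ therefore form a nonzero closed convex subcone, and the dilations $x\mapsto tx$ preserve it. A second application of Lemma \ref{lem6} gives a translation invariant $k\in\KK$ such that
\[
k(0,e)=1,\qquad k(tx,ty)=\lambda(t)k(x,y)\quad(t>0).
\]
The positive function $\lambda$ is multiplicative, and $\lambda(t)=k(0,te)\le\eta(t)^p$. Hence $\lambda(t)=t^{\alpha p}$ for some $\alpha>0$, and $t^\alpha\le\eta(t)$. The triangle inequality for $0,e,2e$ gives $2^\alpha\le2$, so $\alpha\le1$.

By \eqref{eq-cone}, we have $\eta(1)^{-p}\le k(0,u)\le\eta(1)^p$ for every unit vector $u$. Translation invariance and homogeneity now give
\[
\eta(1)^{-1}|x-y|^\alpha\le k(x,y)^{1/p}\le\eta(1)|x-y|^\alpha.
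\]

Finally, write $k(x,y)=\lim_i|\phi_i(x)-\phi_i(y)|^p$, where $\phi_i:E\to\ell_p(E')$ and $\phi_i(0)=0$. For each $x$ the net $(\phi_i(x))$ is eventually bounded. It thus defines an element $b(x)$ of the ultrapower of $\ell_p(E')$ along an ultrafilter containing the tails of the net. Then $|b(x)-b(y)|^p=k(x,y)$, which proves the theorem.\qed

\subsection{The proof of Corollary \ref{cor1}}

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear. If $E'$ is a Hilbert space, then so is every ultrapower of $\ell_2(E')$. Hence Theorem \ref{thm2} with $p=2$ gives $(1)\Rightarrow(3)$.

An embedding as in (3) is a uniform embedding of $E$, so $(3)\Rightarrow(4)$ by Theorem \ref{ThmC}. If (4) holds, then $E$ embeds linearly into $L_{1/2}$, and Schoenberg's embedding gives (3) with $\alpha=1/4$.\qed

\subsection{The proofs of Corollaries \ref{cor2} and \ref{cor3}}

The next lemma uses the familiar homogeneous extension of a mapping between spheres; compare \cite[Chapter 9]{BL}.

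\begin{lem}\label{lem7}
Suppose that the unit sphere of $E$ embeds uniformly into a Hilbert space. Then $E$ is compressible if and only if $E$ embeds uniformly into a Hilbert space.
\end{lem}

\begin{proof}
Every Hilbert space is finitely representable in $\ell_2(E)$ and embeds uniformly into the unit sphere of a Hilbert space. This proves the ``if'' part.

For the converse, choose a uniform embedding $h$ of the unit sphere of $E$ into the unit sphere of a Hilbert space $\mathcal H$. Extend it by $h(tx)=th(x)$ for $t\ge0$. The extension preserves norms, and both it and its inverse are uniformly continuous on bounded sets. So for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{align*}
|h(x)-h(y)|&\le\varepsilon(|x|+|y|)+C_\varepsilon|x-y|,\\
|x-y|&\le\varepsilon(|x|+|y|)+C_\varepsilon|h(x)-h(y)|
\end{align*}
for all $x,y\in E$. Indeed, by homogeneity it is enough to check these inequalities when $|x|+|y|=1$, and there they follow from uniform continuity.

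By Minkowski's inequality, the coordinatewise mapping $\ell_2(E)\to\ell_2(\mathcal H)$ satisfies the same inequalities. They pass to ultrapowers. Thus the unit ball of every space finitely representable in $\ell_2(E)$ embeds uniformly into a Hilbert space. If $E$ is compressible, then so does $E$.
\end{proof}

Let $E$ be as in Corollary \ref{cor2}. If $E$ is incompressible, it is quasiconformally rigid by Theorem \ref{thm1}. If $E$ is compressible, then Lemma \ref{lem7} and Theorem \ref{ThmC} show that it is isomorphic to a subspace of $L_0$. By Corollary \ref{cor1} it then embeds quasisymmetrically into a Hilbert space. This proves Corollary \ref{cor2}.

Now let $E$ be as in Corollary \ref{cor3}. Every space finitely representable in $\ell_2(E)$ is superreflexive. If $E$ were compressible, Theorem \ref{ThmD} would give a copy of some $\ell_p$ in every infinite-dimensional closed subspace of $E$. Hence $E$ is incompressible, and Theorem \ref{thm1} applies.\qed

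\end{document}
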